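\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\usepackage{mathptmx}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Natural}{\mathbb{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\mathbf{1}}
\newcommand{\out}{\mathrm{out}}
\newcommand\qed{\hfill\hbox{\rlap{$\sqcap$}$\sqcup$}}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{One step of replica symmetry breaking and the number of solutions in the random $K$-sat model.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We prove that, for all large $K$, the free energy of the random $K$-sat model is given by the M\'ezard-Parisi formula with one step of replica symmetry breaking, at every temperature and every clause density up to $2^K\log 2$. We deduce the exponential growth rate of the number of solutions at every density below the satisfiability threshold. The proof represents the asymptotic Gibbs measure by a hierarchically exchangeable array and shows that this representation reduces to a single level.
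\end{abstract}
\vspace{0.5cm}
Key words: random $K$-sat, spin glasses, exchangeability.\\
Mathematics Subject Classification (2020): 60K35, 60G09, 82B44

\section{Introduction}

Diluted spin glasses are described in physics by the hierarchical ansatz of M\'ezard and Parisi \cite{MP}, and the representation theorem of Austin and Panchenko \cite{AP} was a step toward justifying it. It is now known \cite{P26,O1} that the free energy of the random $K$-sat model is the infimum of the M\'ezard-Parisi functional over hierarchies of all finite depths. The physicists' solution of this model \cite{MPZ,KMRSZ,MRS} says more: in the satisfiable phase one level is enough, and the resulting formula counts the solutions. We will prove this for large $K$.

Consider a formula on $N$ variables with a Poisson number of clauses of mean $\alpha N$, each clause being the disjunction of $K$ independent uniformly random literals. Let $H(\sigma)$ be the number of clauses violated by $\sigma\in\{-1,+1\}^N$, and let
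$$
Z_N(\beta)=\sum_\sigma e^{-\beta H(\sigma)},\qquad F_N(\alpha,\beta)=\frac1N\,\E\log Z_N(\beta).
$$
The number of solutions is $Z_N(\infty)$. We will write $\kappa=\alpha K$ and $c=1-e^{-\beta}$, with $c=1$ when $\beta=\infty$.

A \emph{one-step order parameter} is a pair $(m,\Pi)$, where $m\in(0,1]$ and $\Pi$ is the law of a random probability measure $\pi$ on $[0,1]$, invariant under the reflection $x\mapsto 1-x$. Each variable $x$ below is generated independently, by first sampling its own $\pi$ from $\Pi$ and then sampling $x$ from $\pi$. We denote by $\E_x$ the average over the second step only. One should think of $x$ as the probability that a literal is false within one cluster of configurations. Let $a$ run over a Poisson number of indices of mean $\kappa$, let $J_a$ be independent symmetric signs, and define
\begin{equation}
f_a=1-c\prod_{j\le K-1}x_{a,j},\qquad z^{\pm}=\prod_{a:\,J_a=\pm1}f_a,\qquad z=z^++z^-.
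\label{z}
\end{equation}
With $\tilde f=1-cx_1\cdots x_K$, the one-step M\'ezard-Parisi functional is
\begin{equation}
\PP_{\alpha,\beta}(m,\Pi)=\frac1m\,\E\log\E_x z^m-\frac{\alpha(K-1)}{m}\,\E\log\E_x\tilde f^{\,m}.
\label{functional}
\end{equation}
Let $\pi^\out$ be the law of $z^-/z$ under $\E_x$ after the change of density $z^m/\E_xz^m$. We say that $(m,\Pi)$ \emph{solves the cavity equation} if $\pi^\out$ has the law $\Pi$.

\begin{theorem}\label{Th1}
There exists $K_0$ such that, for all $K\ge K_0$, $0<\alpha\le 2^K\log2$ and $0<\beta<\infty$,
$$
\lim_{N\to\infty}F_N(\alpha,\beta)=\min_{m,\Pi}\PP_{\alpha,\beta}(m,\Pi),
$$
and the minimum is attained at a solution of the cavity equation.
\end{theorem}

Since $K_0$ does not depend on $\beta$, we can go on to zero temperature. Let $\alpha_s$ be the supremum of the densities at which the formula is satisfiable with high probability. By the first moment, $\alpha_s\le2^K\log 2$.

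\begin{theorem}\label{Th2}
For all $K\ge K_0$ and $0<\alpha<\alpha_s$,
$$
\frac1N\log Z_N(\infty)\longrightarrow\min_{m,\Pi}\PP_{\alpha,\infty}(m,\Pi)
$$
in probability, where the minimum is over the one-step order parameters with $\E\log\E_x(1-x)^m>-\infty$.
\end{theorem}

The closest earlier results are the following. Ding, Sly and Sun \cite{DSS} proved that, for large $K$, the threshold $\alpha_s$ has the value predicted by the one-step ansatz. Sly, Sun and Zhang \cite{SSZ} proved the analogue of Theorem \ref{Th2} for the regular NAE-sat model, whose Gibbs measure was then described in \cite{NSS}. In that model all variables have the same local neighborhood, so that $\Pi$ is a point mass. For $K$-sat, it was shown in \cite{CMR} that replica symmetry fails at low temperature near $\alpha_s$. The bound
\begin{equation}
\limsup_{N\to\infty}F_N(\alpha,\beta)\le\PP_{\alpha,\beta}(m,\Pi)\quad\mbox{for all $(m,\Pi)$ and $\beta<\infty$}
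\label{upper}
\end{equation}
is due to Franz and Leone \cite{FL} and Panchenko and Talagrand \cite{PT}. It holds for odd $K$ as well, as observed by Talagrand (see Section 2 in \cite{P26}). Our task is the matching lower bound. We do not use \cite{DSS} or the main results of \cite{P26,O1}. We do not compute $K_0$, and the case of small $K$ remains open.

The plan of the proof goes back to Talagrand's analysis of the $p$-spin model for large $p$ \cite{T}: divide the Gibbs measure into clusters by rough estimates, identify their weights by the Ghirlanda-Guerra identities, and sharpen the estimates by the cavity method. We carry it out in the framework of \cite{Pspins,PHE,AP,Au}. The main difficulty is that a single clause can change the Gibbs measure by the factor $e^\beta$, while our estimates must be uniform in $\beta$. This is overcome by the negative moment bound in Lemma \ref{LemNeg} and by the choice of the metric in Lemma \ref{LemContr}.

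\section{The case of positive temperature}

In this section $C$ denotes absolute constants, $K$ is larger than an absolute constant, $\alpha\le2^K\log2$, and
$$
\delta=2^{-K/20},\qquad\eps=2^{-K/8},\qquad\eta=e^{-40\beta}.
$$
We will need the theorem of Achlioptas and Peres \cite{AcP} that the formula is satisfiable with high probability at the density $\alpha_0=2^K\log2-K$. Our main tool will be the following case of Theorem 2 in \cite{AP}.

\begin{theorem}[Austin-Panchenko]\label{ThAP}
Suppose that the law of a finite-valued array $(X^{a,\ell}_i)_{a,\ell,i\in\Natural}$ is invariant under permutations of $i$, permutations of $a$, and permutations of $\ell$ performed separately for each $a$. Then the array can be generated in distribution as one measurable function of
$(\omega_\emptyset,\omega_a,w_{a\ell},u_i,v_{ai},v_{a\ell i})$,
where all these random variables are independent and uniform on $[0,1]$.
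\end{theorem}

\subsubsection*{Using the first moment}

\noindent
Let $R=N^{-1}\sum_i\sigma_i\tau_i$ be the overlap of two configurations. We call a set of configurations, or of pairs, \emph{negligible} if, with high probability, its Gibbs probability is exponentially small in $N$. Clusters will matter only when
\begin{equation}
\Delta:=\log2-\alpha c2^{-K}\le\eps^2.
\label{W}
\end{equation}
This condition implies that $\alpha2^{-K}\ge\log2-\eps^2$, $e^{-\beta}\le2\eps^2$ and $\beta\ge K/6$. The next two lemmas are variants of the arguments in \cite{MMZ,AR}.

\begin{lemma}\label{LemGap}
If (\ref{W}) fails then the set $\{|R|>\delta\}$ is negligible. If (\ref{W}) holds then the sets $\{H>\eps N\}$ and $\{|R|>\delta,\ R<1-\delta\}$ are negligible.
\end{lemma}
\textbf{Proof.} Let $t=(1+R)/2$, let $\mathrm h$ be the binary entropy function, and let $I(t)=(1-t^K)\log2-\mathrm h(t)$. For $t\le3/4$ we have $I(t)\ge R^2/2-(3/4)^K$. On $[3/4,1-1/K]$ the function $I$ is bounded below by a positive absolute constant. For $s=1-t\le1/K$ we have $I(t)\ge s(\frac K2\log2-\log\frac es)$. Therefore, $I(t)\ge\delta^2/4$ if $|R|>\delta$ and $R<1-\delta$, while $I(t)\ge-2^{-K/2}$ if $R\ge1-\delta$.

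Suppose that (\ref{W}) fails. Keep each clause with probability $c$ and add fresh clauses with the density $\alpha_0-\alpha c$. The new formula is satisfiable with high probability. Given the original formula, its expected number of solutions is $Z_N(\beta)\exp(-(\alpha_0-\alpha c)2^{-K}N)$. Hence, with high probability, $Z_N(\beta)\ge\frac12\exp N(\Delta-K2^{-K})$. The expected sum of $e^{-\beta H(\sigma)-\beta H(\tau)}$ over the pairs with a given overlap is at most
$$
\exp N\bigl(\log2+\mathrm h(t)-\alpha2^{-K}(2c-c^2t^K)\bigr)\le\exp N\bigl(2\Delta-I(t)-\Delta t^K\bigr).
$$
Since $I(t)+\Delta t^K>3K2^{-K}$ whenever $|R|>\delta$, the first claim follows.

Suppose that (\ref{W}) holds. Satisfying a subformula of density $\min(\alpha,\alpha_0)$ shows that $\min H\le2K2^{-K}N$ with high probability. On the other hand,
$$
\E\sum_{\sigma}e^{-\beta H(\sigma)}\I(H(\sigma)>\eps N)\le e^{-\beta\eps N/2}\,\E Z_N(\beta/2)\le e^{-\beta\eps N/2+2\eps N},
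$$
so $\{H>\eps N\}$ is negligible. Call $\sigma$ \emph{low} if $H(\sigma)\le\eps N$. The number of clauses violated by $\sigma$ or $\tau$ is Poisson with the mean $\alpha2^{-K}(2-t^K)N$. The expected number of low pairs with a given overlap is thus at most $\exp N(CK\eps-I(t))$, and $CK\eps<\delta^2/8$.
\qed

\begin{lemma}\label{LemCore}
If (\ref{W}) holds, one can assign to each $\sigma$ a set $T(\sigma)$ of at most $\delta N$ variables, depending on the formula, so that the pairs $(\sigma,\tau)$ that have $R\ge1-\delta$ and differ at more than $\eta N$ variables outside of $T(\sigma)$ form a negligible set.
\end{lemma}
\textbf{Proof.} It is enough to consider low $\sigma$, whose expected number is at most $e^{CK\eps N}$. A variable \emph{supports} a clause if it carries the only true literal of this clause. Let $T_0$ consist of the variables that support fewer than $45$ clauses or occur in a violated clause. For a set $T$, consider the clauses all of whose literals outside of $T$ are false, and let $Q(T)$ be the sum of $(j-1)_+$ over these clauses, where $j$ is the number of literals in $T$. We claim that, with high probability, for all low $\sigma$,
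\begin{equation}
|T_0|\le2\delta^2N,\qquad Q(T)\le2|T|\ \mbox{ whenever }\ \delta N\le|T|\le2\delta N.
\label{sparse}
\end{equation}
For a fixed $\sigma$, the numbers of supported clauses are independent Poisson variables of mean $\kappa2^{-K}$, independent of $H(\sigma)$. Each is less than $45$ with probability at most $2^{-K/2}$, so this happens for more than $\delta^2N$ variables with probability at most $e^{-\delta^2N}$. Next, if $|T|=sN$ and $e^\lambda=(4K^2s)^{-1}$ then
$$
\log\E e^{\lambda Q(T)}\le N\sum_{j\ge2}\frac{(2Ks)^j}{j!}e^{\lambda(j-1)}\le sN.
$$
Some set of this size violates (\ref{sparse}) with probability at most $(16e^2K^4s)^{sN}\le e^{-\delta N}$. By Harris' inequality, conditioning on $\sigma$ being low can only decrease this probability. The union bound over $\sigma$ proves (\ref{sparse}).

Let $T=T(\sigma)$ maximize $Q(T)-4|T|$ over $T\supseteq T_0$ with $|T|\le2\delta N$. Comparing with $T_0$ and using (\ref{sparse}), we see that $|T|<\delta N$. Given $\tau$ with $R\ge1-\delta$, let $S$ be the set of variables outside of $T$ where $\tau$ differs from $\sigma$. Then $|S|\le\delta N$ and, by maximality, $Q(T\cup S)-Q(T)\le4|S|$.

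Let $\tau^*$ be $\tau$ with the variables in $S$ flipped back. The variables in $S$ support at least $45|S|$ clauses under $\sigma$. Each of these is satisfied by $\tau^*$, and it is violated by $\tau$ unless it has another literal in $T\cup S$, in which case it contributes to $Q(T\cup S)-Q(T)$. Now take a clause violated by $\tau^*$ but not by $\tau$. It meets $S$, and all its literals outside of $T$ are false under $\sigma$. It also meets $T$, because $T$ contains all variables of the clauses violated by $\sigma$. Hence, it too contributes to $Q(T\cup S)-Q(T)$. These two kinds of clauses are distinct and no contribution is negative, so $H(\tau)-H(\tau^*)\ge41|S|$. Since $(\tau^*,S)$ determines $\tau$, the Gibbs probability of such $\tau$ with $|S|>\eta N$ is at most
$\sum_{j>\eta N}\binom Nje^{-41\beta j}\le\sum_{j>\eta N}e^{(1-\beta)j}$.
\qed

\subsubsection*{Using hierarchical exchangeability}

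\noindent
We now pass to the limit, as in \cite{Pspins,PHE}. In the system with $n$ variables, add to $-\beta H$ an independent centered Gaussian process with the covariance $n^{2/3}\sum_{p\ge1}4^{-p}\lambda_p^2R^p$, where $\lambda_p$ are independent and uniform on $[1,2]$. Its maximum is $o(n)$, so it affects neither the free energy nor the negligible sets. By Gaussian interpolation, a uniformly $o(1)$ change of its covariance changes $\E\log Z_n$, and the expected Gibbs averages of bounded functions of finitely many replicas, by $o(1)$.

Take a subsequence along which $F_N$ tends to its lower limit, and let $n$ be uniform on $\{1,\ldots,N\}$. Sample replicas from the Gibbs measure and, independently, a sequence of uniformly random literals. Let $\sigma_i^\ell=+1$ if the $i$th literal is true in the $\ell$th replica, and $\sigma_i^\ell=-1$ otherwise. Under (\ref{W}) we also record the mark $\xi_i^\ell$, which is $0$ if the variable lies in the set $T$ of this replica and is $\sigma_i^\ell$ otherwise. Let $m$ be the probability, given $n$ and $(\lambda_p)$, that two replicas have $R\le1/2$. Along a further subsequence, $m$ and these arrays converge jointly in distribution, and the overlaps become limiting averages over $i$.

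In the limit, the rows $(\sigma_i^\ell)_i$ are i.i.d. from a random measure $G$ on $\{-1,+1\}^\Natural$, whose average we denote by $\la\cdot\ra$. Inside this average, the letter $x$ in expressions such as (\ref{z}) stands for $\I(\sigma_i=-1)$, with a different coordinate $i$ for each $x$. By Lemma \ref{LemGap}, $R>1/2$ is an equivalence relation on the replicas, and we call its classes \emph{clusters}. The limit has the following standard properties.
\begin{enumerate}
\item[(a)] Given $m$ and the first $\ell$ rows with their marks, the next replica joins a cluster containing $\ell'$ of them with probability $(\ell'-m)/\ell$.
\item[(b)] Take $k$ independent copies $z_i^\pm$ of (\ref{z}). Reweight $G$ by $z_1\cdots z_k$, add $k$ new coordinates that are conditionally independent and equal to $\pm1$ with probabilities $z_i^\pm/z_i$, and erase the coordinates used in $z_1,\ldots,z_k$. The resulting random measure has the same law as $G$.
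\item[(c)] $\liminf F_N=\E\log\la z\ra-\E\log\la\prod_a\tilde f_a\ra$, where the product has a Poisson number of factors of mean $\alpha(K-1)$.
\end{enumerate}
Property (a) is the Ghirlanda-Guerra identity for the function $\I(R>1/2)$, which is continuous on the support of the overlap. It follows from Theorem 3.2 in \cite{Pbook}, because $\log Z_n$ has fluctuations $O(\sqrt n)=o(n^{2/3})$. The proof of that theorem allows any bounded test function of the replicas that does not depend on the Gaussian process; compare \cite{PHE}.

For (b), consider the system with $n+k$ variables. The number of clauses that avoid the new variables is Poisson with the mean $\alpha n-\alpha k(K-1)+o(1)$, which is $o(1)$-close in total variation to Poisson with the mean $\alpha n$. Each new variable lies in asymptotically Poisson($\kappa$) other clauses, and with high probability no clause has two new literals. The covariances of the two perturbations differ by $o(1)$. Since the laws of $n$ and $n+k$ are $o(1)$-close, (b) follows. The same decomposition with $k=1$ computes $\E\log Z_{n+1}-\E\log Z_n$, and averaging these increments gives (c). This is the Aizenman-Sims-Starr scheme \cite{ASS}.

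By (a), the clusters form a Chinese restaurant process. There is one cluster if $m=0$, and all clusters are singletons if $m=1$. Otherwise, their ordered weights $(V_a)$ have the Poisson-Dirichlet distribution $PD(m)$, and $\log V_a/\log a\to-1/m$. Thus $m$ is a function of $G$ which is not changed by the operation in (b), and (b) holds conditionally on $m$. From now on we condition on a typical value of $m$. Identities obtained from the finite system remain valid, since they can be multiplied by a continuous function of $m$ before taking the limit.

Let $0<m<1$. By (a), the conditional law of finitely many rows given the whole partition into clusters depends only on the partition of these rows. Therefore, if $(a,\ell)$ denotes the $\ell$th replica in the $a$th heaviest cluster, the array $(\sigma_i^{a,\ell+1},\xi_i^{a,1})$ is independent of $(V_a)$ and satisfies the assumption of Theorem \ref{ThAP}. (This is the one-level case of the main result of \cite{PHE}.) Averaging over the last argument in the representation, we obtain two functions
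$$
x(\gamma,w,u,v)\in[0,1],\qquad\xi(\gamma,u,v)\in\{-1,0,+1\},\qquad\mbox{where }\ \gamma=(\omega_\emptyset,\omega).
$$
Here $\xi$ has no replica arguments because the mark $\xi_i^{a,1}$ does not depend on $\ell$. We have $G=\sum_aV_aG_a$, where $G_a$ is the mixture over $w$ of the product measures with
$$
\p(\sigma_i=-1)=x(\omega_\emptyset,\omega_a,w,u_i,v_{ai}).
$$
If $m=0$, the Aldous-Hoover representation gives the same description with $G=G_1$. If $m=1$, it represents $G$ as a mixture over $\omega$ of product measures given by a function $x(\gamma,u)$, and we regard $v$ and $w$ as absent. Theorem \ref{Th1} will follow from the next statement.

\begin{proposition}\label{prop}
We have $m>0$, and the law of $G$ can be generated as above by a function $x$ that depends only on $(\omega_\emptyset,u,v)$.
\end{proposition}

Let $0<m<1$, and let $\hat G$ be the law of $G_a$ given $\omega_\emptyset$ and $(u_i)$. It is the empirical measure of the sequence $(G_a)$ and, hence, a function of $G$. For a positive function $F$ of finitely many $x_i=x(\gamma,w,u_i,v_i)$, affine in each of them, we write
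$$
\bar F=\int F\,dw,\qquad[F]=\hat G(\bar F^m)=\int\bar F^m\,d\omega\prod_idv_i.
$$
For $m=1$ the last integral is $\la F\ra$. Suppose that $G$ is reweighted by $F$. By the invariance property of $PD(m)$ (Theorem 2.6 in \cite{Pbook}), the reordered clusters are i.i.d. from $\hat G$ with the density $\bar F^m/[F]$, independently of their new weights, and
\begin{equation}
\E\log\la F\ra=\frac1m\E\log[F].
\label{logPD}
\end{equation}
Consider an event for one replica, or for two replicas in the same cluster, and let $p$ be its probability within a cluster reweighted by $F$. Then its expected probability under the reweighted $G$ is at most
\begin{equation}
\E\bigl(\hat G(\bar F^mp)/[F]\bigr),
\label{tilt}
\end{equation}
with equality in the case of one replica. It also follows that the operation in (b), with the density proportional to $(\overline{z_1\cdots z_k})^m$, preserves the law of $\hat G$. In particular, for $y_i=1-cx_i$,
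\begin{equation}
[y_1\cdots y_k]\stackrel d=\frac{[\prod_{i\le k}(z_i-cz_i^-)]}{[z_1\cdots z_k]}\ge2^{-k}[z_1^+\cdots z_k^+].
\label{cavy}
\end{equation}
Both (\ref{logPD}) and (\ref{cavy}) hold for $m=1$ as well.

\begin{lemma}\label{LemApriori}
If $m<1$ then (\ref{W}) holds, $e^{-\beta m}\le8\eps$ and, for almost all $(\gamma,w)$,
\begin{equation}
\p(\xi=0)\le\delta,\qquad\p(\xi\ne0,\ \sigma\ne\xi)\le\eta,\qquad\p(\bar x\ge1-e^{-2\beta})\ge\frac12-\delta,
\label{firm}
\end{equation}
where the probabilities refer to the randomness of one coordinate. In particular, $m>0$. For all $m$, the function $\mu=\int x\,dv$ satisfies, for almost all $(\gamma,w)$,
\begin{equation}
\int\mu\,du=\frac12,\qquad\int(1-2\mu)^2\,du\le\delta.
\label{balanced}
\end{equation}
\end{lemma}
\textbf{Proof.} If $m<1$ then (\ref{W}) holds by Lemma \ref{LemGap}. The first two bounds in (\ref{firm}) follow from Lemma \ref{LemCore} and the law of large numbers. Since the literals have random signs, $\p(\xi=1)=\p(\xi=-1)$, and the third bound follows by Markov's inequality.

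By the Mecke formula for Poisson processes, the expected Gibbs average of $H/n$ is $\alpha$ times the expected probability that an added random clause is violated after the reweighting by $\tilde f$. If all $K$ literals have $\bar x\ge1-e^{-2\beta}$, which happens with probability at least $2^{-K-1}$, then the clause is violated within the reweighted cluster with probability at least $1/2$. By Lemma \ref{LemGap} and (\ref{tilt}), which is trivially true for $m=0$, we get $\eps\ge\alpha2^{-K-2}e^{-\beta m}\ge e^{-\beta m}/8$.

The first equation in (\ref{balanced}) is again due to the random signs. The overlap of two replicas in different clusters is the scalar product in $L^2(du)$ of two conditionally independent copies of $1-2\mu$, and it is at most $\delta$. By continuity, the same bound holds for any two points in the support of their law, including equal ones.
\qed

\subsubsection*{Using the cavity equation}

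\noindent
The next lemma shows that added clauses rarely remove most of the mass of $\hat G$. Let us call $\hat f=1-cx_1\cdots x_{K-2}$ a \emph{short clause}.

\begin{lemma}\label{LemNeg}
For $0\le\lambda\le100$, all $M,k\ge1$, and short clauses on disjoint coordinates,
$$
\E[\hat f_1\cdots\hat f_M]^{-\lambda}\le(1+C2^{-K})^M,\qquad\E[z_1\cdots z_k]^{-\lambda}\le e^{CKk}.
$$
\end{lemma}
\textbf{Proof.} Let $F=\hat f_1\cdots\hat f_M\,y_1\cdots y_k$, with all coordinates distinct, and let
$$
A(M,k)=\E[F]^{-\lambda},\qquad\rho(\lambda)=\sup_{k\ge1}A(0,k)^{1/k}.
$$
Consider one more short clause $\hat f$ on new coordinates $x_1,\ldots,x_{K-2}$. Obviously, $[F\hat f]\ge[F(1-cx_1)]$. Since $t^m\ge t$ on $[0,1]$, we also have
$$
[F\hat f]\ge[F](1-P),\qquad P=\int\prod_{j=2}^{K-2}\mu(\gamma,w,u_j)\,d\nu(\omega,w),
$$
where $\nu$ is the marginal of the density $\bar F^{m-1}F/[F]$ and does not depend on the new coordinates. Condition on everything except $u_2,\ldots,u_{K-2}$. By (\ref{balanced}), $\E P=2^{3-K}$ and $\int\mu^Kdu\le(3/4)^K+4\delta\le5\delta$. By Jensen's inequality,
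$$
\p(P>1/2)\le2^K\E P^K\le2^K(5\delta)^{K-3}\le\delta^{K/2}.
$$
Using the first lower bound when $P>1/2$ and the second one otherwise, we get
$$
A(M+1,k)\le(1+C2^{-K})A(M,k)+\delta^{K/2}A(M,k+1).
$$
By induction on $M$,
\begin{equation}
A(M,k)\le\rho^k\bigl(1+C2^{-K}+\delta^{K/2}\rho\bigr)^M.
\label{AMk}
\end{equation}
The product $z_1^+\cdots z_k^+$ is bounded below by a product of Poisson($\kappa k$) short clauses. Hence, (\ref{cavy}) and (\ref{AMk}) give
$$
\rho\le\exp\bigl(CK+\kappa\delta^{K/2}\rho\bigr).
$$
Since $\kappa\le K2^K$, the inequality $\rho\le\delta^{-K/4}$ implies the strictly stronger one, $\rho\le e^{CK+1}$. Now, $\rho(0)=1$, and $\log\rho$ is Lipschitz in $\lambda$ because $e^{-\beta k}\le[y_1\cdots y_k]\le1$. Therefore, $\rho\le e^{CK+1}$ on $[0,100]$, and both claims follow from (\ref{AMk}).
\qed

\subsubsection*{Using disagreement percolation}

\noindent
We will now remove the variable $w$, using the switching argument of van den Berg \cite{vdB}.

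\begin{lemma}\label{LemPure}
The function $x$ does not depend on $w$, up to a null set.
\end{lemma}
\textbf{Proof.} Only $m<1$ is relevant, and the bounds below are uniform in $m$, so they can be averaged over $m$. Take two replicas in the finite system. A clause is \emph{active} if none of its literals is true in both. A \emph{path} of length $\ell$ consists of $\ell+1$ distinct variables at which the replicas disagree, with consecutive ones joined by distinct active clauses. Let $\chi_\ell$ be the upper limit of the probability that $R>1/2$ and a path of length $\ell$ starts from a random variable. We first show that $\chi_\ell\to0$.

Apply the Mecke formula to the $\ell$ clauses of the path. Their total weight $F$ lies in $[e^{-\beta\ell},1]$. It is bounded below by the product of the $\ell$ short clauses formed by the literals that are not on the path, which we call \emph{side} literals. Let $p$ be the probability, within a cluster reweighted by $F$, that the two replicas disagree along the path and no side literal is true in both. By (\ref{tilt}), H\"older's inequality and Lemma \ref{LemNeg},
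\begin{equation}
\chi_\ell\le(\alpha K^2)^\ell\,\E\frac{\hat G(p)}{[F]}\le(2\alpha K^2)^\ell(\E p)^{0.99}.
\label{paths}
\end{equation}
Let $X$ be the number of path variables with $\xi\ne0$ plus the number of side literals with $\xi=+1$. Given $\gamma$, the marks are independent, so by (\ref{firm}),
$$
\p(X\le\ell/2)\le\delta^{-\ell/2}\,\E\delta^X\le\delta^{-\ell/2}(2\delta)^\ell\Bigl(\frac12+\delta\Bigr)^{(K-2)\ell}\le\bigl(10\sqrt\delta\,2^{-K}\bigr)^\ell.
$$
On the event that defines $p$, one of the replicas differs from $\xi$ at each coordinate counted by $X$. Before the reweighting, and given $\gamma$ and the two values of $w$, this happens independently at different coordinates with probability at most $2\eta$. The reweighting costs at most $e^{2\beta\ell}$. Since $\beta\ge K/6$,
$$
\E\,p\,\I(X>\ell/2)\le\bigl(e^{2\beta}\,2^K\sqrt{2\eta}\bigr)^\ell\le4^{-K\ell}.
$$
As $0.99\,(1+1/40)>1.01$, (\ref{paths}) yields $\chi_\ell\le2(CK^22^{-0.01K})^\ell\to0$.

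Next, take four replicas and two random variables $i,j$, and consider
\begin{equation}
\I\Bigl(R_{1,2}>\frac12,\ R_{3,4}>\frac12,\ R_{1,3}+R_{2,3}>1\Bigr)\prod_{k\in\{i,j\}}(\sigma_k^1-\sigma_k^2)(\sigma_k^3-\sigma_k^4).
\label{four}
\end{equation}
The ball $B$ of radius $\ell$ around $i$ has a size bounded in probability and, with high probability, does not contain $j$. At the cost of $o(1)$, we can fix the spins in $B$ in the argument of the Gaussian perturbation. Suppose that no path of length $\ell$ for $\sigma^1,\sigma^2$ starts from $i$, and exchange $\sigma^1$ and $\sigma^2$ on all variables that can be reached from $i$ by paths. They all lie in $B$. Inactive clauses remain satisfied in both replicas, and each active clause that meets these variables has its two restrictions exchanged. This involution therefore preserves the Gibbs weight of the pair, and it changes the sign of (\ref{four}).

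Hence, the limiting expectation of (\ref{four}) is at most $16\chi_\ell$ for every $\ell$, so it is zero. This limit equals $4\E\sum_aV_a^4\,\mathrm{Cov}_{G_a}(\sigma_1,\sigma_2)^2$. Thus, given $\gamma$, two independent copies of $x-\bar x\in L^2(dw)$ are almost surely orthogonal, which forces $x=\bar x$.
\qed

\subsubsection*{Using a contraction}

\noindent
Each cluster is now a product measure, which we identify with the sequence $(x_i)$. Let $\pi_\gamma(u)$ be the law of $x(\gamma,u,v)$ in $v$; it is a point mass if $m=1$. Then $\hat G$ is the mixture over $\omega$ of the product measures $\bigotimes_i\pi_\gamma(u_i)$. This decomposition is determined by $\hat G$ itself. Indeed, fix $\omega_\emptyset$ and $(u_i)$. The kernel $\pi_\gamma$ is a tail function of $(x_i)$, by the law of large numbers for the pairs $(u_i,x_i)$, and product measures are tail trivial. So the components are the conditional laws of $\hat G$ given the tail $\sigma$-algebra. When $m=1$, the same argument applies to $G$.

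Let $D_i=\E_xz_i^m$ and $D_i^\pm=\E_x(z_i^\pm)^m$, where the inputs have the laws $\pi_\gamma(u)$. The operation in (b) sends each of the above product measures to a product measure. Therefore, we can restate it as follows.
\begin{enumerate}
\item[(b$'$)] Reweight $d\omega$ by $D_1\cdots D_k/[z_1\cdots z_k]$ and replace the coordinates used in $z_1,\ldots,z_k$ by $\pi_1^\out,\ldots,\pi_k^\out$. This preserves the law of the random distribution of the sequence $(\pi_\gamma(u_i))_i$ under $d\omega$.
\end{enumerate}
For one clause in (\ref{z}), let $g=\E_xf^m$ and $b=\E_xf^{m/2}$. Let us also denote
$$
Y(\pi)=\Bigl(\int(1-cx)^m\,d\pi(x)\Bigr)^{-1}.
$$
If the inputs of the clause have the laws $\pi_j$ and the means $\mu_j$ then
\begin{equation}
1-b\le1-g\le\prod_j\mu_j,\qquad\frac1g\le\min_jY(\pi_j),\qquad b\le\sqrt g.
\label{gb}
\end{equation}
Moreover, $D^\pm=\prod_{a:J_a=\pm1}g_a$ and $\max(D^+,D^-)\le D\le D^++D^-$.

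\begin{lemma}\label{LemY}
For almost all $\gamma$, $\int Y(\pi_\gamma(u))^4\,du\le e^{CK}$.
\end{lemma}
\textbf{Proof.} For $\lambda\in[0,4]$, let $M(\lambda)$ be the essential supremum of $\int Y(\pi_\gamma(u))^\lambda du$. It is the limit of the $k$th root of $\E\prod_{i\le k}Y(\pi_\gamma(u_i))^\lambda$. Since $Y(\pi^\out)\le2/D^+$, property (b$'$) and the Cauchy-Schwarz inequality bound this expectation by
$$
2^{5k}\Bigl(\E\prod_{i\le k}(D_i^+)^{-2\lambda}\Bigr)^{1/2}\Bigl(\E[z_1\cdots z_k]^{-2}\Bigr)^{1/2}.
$$
If $\mu_j\le3/4$ for some $j\ge3$ then $g^{-2\lambda}\le1+C\prod_j\mu_j$. Otherwise, we use that $g^{-2\lambda}\le Y(\pi_1)^\lambda Y(\pi_2)^\lambda$. By (\ref{balanced}), given $\gamma$, the mean of $g^{-2\lambda}$ is at most $1+C2^{-K}+(4\delta)^{K-3}M^2$. Together with Lemma \ref{LemNeg}, this gives
$$
M\le\exp\bigl(CK+\kappa(4\delta)^{K-3}M^2\bigr).
$$
As before, $M\le\delta^{-K/4}$ implies $M\le e^{CK+1}$, and we conclude by continuity in $\lambda$, starting from $M(0)=1$.
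\qed

\begin{lemma}\label{LemContr}
The measure $\pi_\gamma(u)$ does not depend on $\omega$, up to a null set.
\end{lemma}
\textbf{Proof.} For $m<1$, let $d(\pi,\pi')$ be the supremum of $|\int\varphi\,d\pi-\int\varphi\,d\pi'|$ over absolutely continuous functions with
\begin{equation}
|\varphi'(x)|\le m\bigl(x(1-x)\bigr)^{m/2-1}.
\label{Lip}
\end{equation}
The integral of the right hand side is $4\Gamma(1+m/2)^2/\Gamma(1+m)\le4$, so we may assume that $|\varphi|\le4$. For $m=1$, let $d(\delta_x,\delta_{x'})=|x-x'|$.

Take $\gamma,\gamma',\gamma''$ with the same $\omega_\emptyset$ and independent $\omega,\omega',\omega''$, and use primes for the corresponding quantities. Let $d_*^2=\int d(\pi_\gamma(u),\pi_{\gamma'}(u))^2du$, and let $d_\out$ be the distance between the measures $\pi^\out$ for $\gamma$ and $\gamma'$. By (b$'$) and Jensen's inequality,
$$
\E d_*^2=\E\,d_\out^2\frac{DD'}{[z]^2}\le\E\,d_\out^2\frac{DD'}{(D'')^2}.
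$$
It is therefore enough to show that, conditionally on $\gamma,\gamma',\gamma''$,
\begin{equation}
\E\,d_\out^2\frac{DD'}{(D'')^2}\le\frac12d_*^2.
\label{goal}
\end{equation}
All expectations in the rest of the proof are conditional in this sense. Since $(D'')^2\ge\prod_ag''_a$, the ratio $DD'/(D'')^2$ is at most the sum over $\iota,\iota'\in\{-1,+1\}$ of $\prod_aW_a$, where
$$
W=g^{\I(J=\iota)}(g')^{\I(J=\iota')}/g''.
$$
We fix $\iota$ and $\iota'$ and proceed in three steps.

\emph{Step 1: one clause.} For its $j$th input, let $d_j=d(\pi_j,\pi_j')$, and let $p_j$ and $Y_j$ be the largest of the three means and of the three values of $Y$. Define
$$
P=\prod_lp_l,\qquad P_j=\prod_{l\ne j}p_l,\qquad U_j=\min\Bigl(\frac1{1-P_j},\ \min_{l\ne j}Y_l\Bigr).
$$
The pair $(P_j,U_j)$ is independent of $d_j$ and, by (\ref{gb}), each of $g,g',g''$ is at least $1/U_j$. By (\ref{balanced}), $\E p_l^r\le2^{-r}+C\sqrt\delta$ for $r=1,2$, and $\p(p_l>3/4)\le12\delta$. We have $U_j\le4$ unless $p_l>3/4$ for all $l\ne j$. By Lemma \ref{LemY}, this event contributes at most $e^{CK}(12\delta)^{K-3}$ to $\E U_j^4$. Hence,
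\begin{equation}
\E P_j^rU_j^4\le C2^{-rK},\qquad r=1,2.
\label{PU}
\end{equation}
Let us denote
$$
L=\log\frac g{g'},\qquad q=\sum_jd_jP_jU_j,\qquad\theta=\frac{\max(b,b')}{\min(g,g')^{1/2}}.
$$
For $t\in(0,1]$, the function $t^{-1}(1-tx)^m$ satisfies (\ref{Lip}), and it is affine if $m=1$. Replacing the inputs one at a time, we get $|g-g'|\le\sum_jd_jP_j$ and $|L|\le q$. For every $j$, both $W$ and $\theta$ are at most $U_j$, and the average of $WJ$ over the sign $J$ is at most $2P_jU_j$ in absolute value. By (\ref{PU}),
\begin{equation}
\E Wq^2\le CK^24^{-K}d_*^2,\quad|\E WJL|\le CK4^{-K}d_*,\quad\E W\theta q\le CK2^{-K}d_*.
\label{one}
\end{equation}
Next, we claim that
\begin{equation}
\kappa(\E W-1)\le1\qquad\mbox{and, if $m<1$,}\qquad\kappa(\E W\theta^2-1)\le1-K.
\label{two}
\end{equation}
Up to errors bounded by $CP_1^2U_1^2$, whose mean is $O(4^{-K})$, we can replace $W-1$ by
$$
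(1-g'')-\I(J=\iota)(1-g)-\I(J=\iota')(1-g'),
$$
and $W\theta^2-W$ by $(1-\min(g,g'))-2(1-\max(b,b'))$. If $m=1$ then $g,g',g''$ have the same mean by (\ref{balanced}), and we are done. If $m<1$, let $n_j$ be the mass that $\pi_j$ gives to $[1-e^{-2\beta},1]$. Then $n_j\le\mu_j+e^{-2\beta}$ and, by (\ref{firm}), $\E n_j\ge1/2-\delta$. With (\ref{balanced}), this gives $\E|n_j-1/2|\le C\sqrt\delta$. When all inputs lie in this interval, $f\le2e^{-\beta}$ and, by Lemma \ref{LemApriori}, $f^{m/2}\le4\sqrt\eps$. Thus $1-g$, $1-b$ and their primed versions all lie between
$$
(1-4\sqrt\eps)\prod_j\min(n_j,n_j',n_j'')\qquad\mbox{and}\qquad P.
$$
Both of these have the mean $2^{1-K}(1+O(K\sqrt\delta))$. Since $K\le\kappa2^{1-K}\le2K$ under (\ref{W}), this proves (\ref{two}).

\emph{Step 2: the output.} We will show that
\begin{equation}
d_\out\le C\Bigl|\sum_aJ_aL_a\Bigr|+C\,\I(m<1)\sum_aq_a\prod_{a'\ne a}\theta_{a'}.
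\label{dout}
\end{equation}
Let $\Sigma=D^++D^-$ and $r=D^-/\Sigma$. Then $|r-r'|\le|\sum_aJ_aL_a|$, which settles the case $m=1$. For $m<1$, take $\varphi$ as in (\ref{Lip}) with $|\varphi|\le4$, and let
$$
\psi(x)=\varphi(x)-\varphi(0)(1-x)^m-\varphi(1)x^m,\qquad\Psi_\varphi=\E_xz^m\psi(z^-/z).
$$
Then
$$
\int\varphi\,d\pi^\out=\frac{\varphi(0)(1-r)+\varphi(1)r+\Psi_\varphi/\Sigma}{1+\Psi_1/\Sigma},
$$
and the denominator is $D/\Sigma\ge1/2$. It remains to bound $|\Psi_\varphi/\Sigma-\Psi_\varphi'/\Sigma'|$ for all such $\varphi$, including $\varphi=1$.

The function $\psi/9$ satisfies (\ref{Lip}) and vanishes at $0$ and $1$, so $|\psi(x)|\le C(x(1-x))^{m/2}$. It follows that
$$
|z^m\psi(z^-/z)|\le C(z^+z^-)^{m/2},\qquad\Bigl|z^\pm\frac\partial{\partial z^\pm}\,z^m\psi(z^-/z)\Bigr|\le Cm(z^+z^-)^{m/2}.
$$
The first bound gives $|\Psi_\varphi|\le C\prod_ab_a$. To use the second one, write $f_a=1-tx_{a,j}$. The derivative of $z^m\psi(z^-/z)$ in $x_{a,j}$ is bounded in absolute value by
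$$
Cm\,t\,f_a^{m/2-1}\prod_{a'\ne a}f_{a'}^{m/2}\le Ct\prod_{a'\ne a}f_{a'}^{m/2}\cdot m\bigl(x_{a,j}(1-x_{a,j})\bigr)^{m/2-1}.
$$
Replacing the inputs one at a time, clause by clause, we obtain
$$
|\Psi_\varphi-\Psi_\varphi'|\le C\sum_a\sum_jd_{a,j}P_{a,j}\prod_{a'\ne a}\max(b_{a'},b'_{a'}).
$$
By symmetry, we may suppose that $\Sigma\ge\Sigma'$. Then $1-\Sigma'/\Sigma\le\sum_a|L_a|$ and
$$
\Bigl|\frac{\Psi_\varphi}\Sigma-\frac{\Psi'_\varphi}{\Sigma'}\Bigr|\le\frac{|\Psi_\varphi-\Psi'_\varphi|}\Sigma+\frac{|\Psi'_\varphi|}{\Sigma'}\sum_a|L_a|.
$$
Since $\Sigma\ge\prod_a\sqrt{g_a}$, $\Sigma'\ge\prod_a\sqrt{g_a'}$ and $b_a'\le\sqrt{g_a'}$, both terms are bounded as in (\ref{dout}).

\emph{Step 3: averaging.} For a Poisson($\kappa$) number of i.i.d. triples, the Mecke formula gives
$$
\E\prod_aW_a\Bigl(\sum_aq_a\prod_{a'\ne a}\theta_{a'}\Bigr)^2=e^{\kappa(\E W\theta^2-1)}\Bigl(\kappa\E Wq^2+(\kappa\E W\theta q)^2\Bigr).
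$$
For $m<1$, this is at most $CK^4e^{-K}d_*^2$ by (\ref{one}) and (\ref{two}). The same identity with $(q,\theta)$ replaced by $(JL,1)$ bounds the contribution of the first term in (\ref{dout}) by $CK^42^{-K}d_*^2$. This proves (\ref{goal}).
\qed

\medskip
\noindent
Lemmas \ref{LemApriori}, \ref{LemPure} and \ref{LemContr} prove Proposition \ref{prop}, since we can take $x$ to be the quantile function of $\pi_\gamma(u)$ evaluated at $v$.

\medskip
\noindent
\textbf{Proof of Theorem \ref{Th1}.} Given $m$ and $\omega_\emptyset$, the measures $\pi_\gamma(u_i)$ are i.i.d. with some law $\Pi$, which is their empirical measure. Compare the conditional laws of the first coordinate given this empirical measure before and after the operation (b$'$). This shows that, almost surely, $\pi^\out$ has the law $\Pi$. In particular, $\Pi$ is invariant under the reflection. By (c) and (\ref{logPD}),
$$
\liminf_{N\to\infty}F_N(\alpha,\beta)=\E\,\PP_{\alpha,\beta}(m,\Pi).
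$$
Together with (\ref{upper}), this shows that the limit exists and that almost every $(m,\Pi)$ is a minimizer.
\qed

\section{The case of zero temperature}

In this section the constants $C_K$ may depend on $K$. Let $F(\alpha,\beta)$ be the limit in Theorem \ref{Th1}. By the usual concentration inequalities, it is also the limit of $N^{-1}\log Z_N(\beta)$ in probability. It decreases in $\alpha$ and $\beta$, and it lies in $[0,\log2]$ for $\alpha<\alpha_s$. Let
$$
S(\alpha)=\lim_{\beta\to\infty}F(\alpha,\beta).
$$
We will first identify $S(\alpha)$ and then show that it counts the solutions.

\subsubsection*{Using the case of positive temperature}

\begin{lemma}\label{LemS}
The function $S$ is continuous on $(0,\alpha_s)$ and is equal there to the minimum in Theorem \ref{Th2}.
\end{lemma}
\textbf{Proof.} Let $(m,\Pi)$ be a minimizer for $(\alpha,\beta)$ constructed above. By Lemma \ref{LemY}, $\int Y^4d\Pi\le C_K$. Consider $\Lambda(t)=m\PP_{t,\beta}(m,\Pi)$ as a function of the density $t$. Adding one clause in (\ref{z}) multiplies $D$ by a factor between $g$ and $1$, so (\ref{gb}) implies that $|\Lambda'|,|\Lambda''|\le C_K$. At $t=\alpha$, the cavity equation shows that this factor has the same law as $\E_x\tilde f^{\,m}$. If $m<1$ then, by Lemma \ref{LemApriori},
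$$
\Lambda'(\alpha)=\E\log\E_x\tilde f^{\,m}\le-\E(1-\tilde f^{\,m})\le-2^{-K-1}.
$$
For $0<t<\alpha_s-\alpha$, the bound (\ref{upper}) now gives
$$
0\le mF(\alpha+t,\beta)\le m\log2-2^{-K-1}t+C_Kt^2.
$$
Hence, $m$ is bounded away from zero, uniformly over $\beta$ and over $\alpha$ bounded away from $\alpha_s$. Since $0\le F(\alpha-t,\beta)-F(\alpha,\beta)\le C_Kt/m$, the function $S$ is locally Lipschitz.

If an order parameter satisfies the integrability condition in Theorem \ref{Th2} then $\PP_{\alpha,\beta}\to\PP_{\alpha,\infty}$ by dominated convergence, so $S(\alpha)\le\PP_{\alpha,\infty}$. Conversely, along some sequence $\beta\to\infty$ the minimizers converge weakly to a pair $(m,\Pi)$ with $m>0$. The bound on $\int Y^4d\Pi$ passes to the limit and makes the logarithms in (\ref{functional}) uniformly integrable. So this pair satisfies the integrability condition, and $\PP_{\alpha,\infty}(m,\Pi)=S(\alpha)$.
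\qed

\subsubsection*{Using deletion of variables}

\noindent
We need to turn configurations that violate few clauses into solutions of a slightly smaller formula. The comparison of clauses of different lengths used below goes back to Friedgut \cite{Fr}; see also \cite{AM}. A deletion estimate for satisfiability appears in \cite{O2}. The version here is relative to an arbitrary set of configurations, which will allow us to count.

Let the clauses arrive at unit rate, and let $\Phi_t$ consist of those that arrive strictly before time $t$. For a set of variables $U$, we say that $(\sigma,U)$ \emph{survives} a clause if the clause is satisfied by $\sigma$ or meets $U$. Fix $\alpha'\le2^K\log2$, $\zeta\in(0,1/2)$ and a nonempty set $A$ of configurations, and let $j_*=\lfloor\zeta N\rfloor$. For $0\le j\le j_*$, let $t_j$ be the last time $t\le\alpha'N$ at which some pair $(\sigma,U)$ with $|U|=j$ and the Hamming distance $\mathrm{dist}(\sigma,A)\le j_*-j$ survives $\Phi_t$.

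\begin{lemma}\label{LemDel}
Uniformly in $A$, we have $\E(t_{j_*}-t_0)_+\le C_K\zeta^{1/3}N$.
\end{lemma}
\textbf{Proof.} Fix $j<j_*$ and a variable $i$. Let $\mathcal S_t$ be the set of pairs $(\sigma,U)$ with $|U|=j$, $i\notin U$ and $\mathrm{dist}(\sigma,A)\le j_*-j-1$ that survive the clauses of $\Phi_t$ not containing $i$. Let $t^i$ be the last time $t\le\alpha'N$ when $\mathcal S_t$ is nonempty. We will show that
\begin{equation}
\p(t^i-t_j>L)\le C_KL^{-3/2}.
\label{tail}
\end{equation}
We may assume that $L$ is large and $L\le\alpha'N$.

Except with probability $O(N^{-3})$, no clause of $\Phi_{\alpha'N}$ contains $i$ more than three times. Form two lists, from the clauses that contain $i$ only positively and only negatively, and keep $K-3$ of the other literals in each clause. These are two i.i.d. Poisson lists of random $(K-3)$-clauses, of bounded mean length, independent of $(\mathcal S_t)$. If a member of $\mathcal S_t$ survives one of the lists, we can choose the value of $i$ to satisfy all the other clauses that contain $i$, which gives $t_j\ge t$. Let $\phi_t$ be the conditional probability that one list leaves no survivors in $\mathcal S_t$. It is nondecreasing in $t$, and
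\begin{equation}
\p(t^i-t_j>L)\le\E\,\phi_{t^i-L}^2\,\I(t^i>L)+O(N^{-3}).
\label{square}
\end{equation}

For any set of pairs, let $s$ be the fraction of literals, on the variables other than $i$, that are false and outside of $U$ for all its members. One random $(K-3)$-clause leaves no survivors with probability $s^{K-3}$. If we use $\ell\ge2$ random $K$-clauses instead, this probability is at least
$$
1-(1-s^K)^\ell\ge s^{K-3}-(2/\ell)^{(K-3)/3}.
$$
This inequality is obvious when $\ell s^3<2$. Otherwise, note that $1-s^{K-3}\ge(1-s^K)/2$. This suffices if $s^K\ge1/2$, and if $s^K<1/2$ it gives $-\log(1-s^{K-3})\le2s^{K-3}\le\ell s^K$.

Take $\ell=\lceil L^{1/10}\rceil$. A list is longer than $\ell$ with probability $o(L^{-3/4})$. Replacing its clauses one at a time, conditionally on the others, we see that if $\phi_t\ge L^{-3/4}$ then $\ell^2$ random $K$-clauses leave no survivors in $\mathcal S_t$ with probability at least $L^{-3/4}/2$. Except with exponentially small probability, a time interval of length $L$ supplies at least $L^{4/5}/10$ such batches. Apply this at the stopping time when $\phi_t$ reaches $L^{-3/4}$. We find that the event $\{t^i>L,\ \phi_{t^i-L}\ge L^{-3/4}\}$ has probability at most $C_KL^{-2}$, and (\ref{square}) implies (\ref{tail}).

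If $(\sigma,U)$ realizes $t_{j+1}$ then $t^i\ge t_{j+1}$ for each of the $j+1$ variables $i\in U$. Summing (\ref{tail}) over $i$, we get
$$
\p(t_{j+1}-t_j>L)\le\frac{C_KN}{j+1}L^{-3/2},\qquad\E(t_{j+1}-t_j)_+\le C_K\Bigl(\frac N{j+1}\Bigr)^{2/3}.
$$
It remains to sum over $j<j_*$.
\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{Th2}.} Since $Z_N(\infty)\le Z_N(\beta)$, the growth rate is at most $S(\alpha)$. If $S(\alpha)=0$, the lower bound follows from satisfiability. Otherwise, take $0<s<s'<S(\alpha)$. By Lemma \ref{LemS}, there is $\alpha'\in(\alpha,\alpha_s)$ with $S(\alpha')>s'$. Let $A$ contain each configuration independently with probability $e^{-s'N}$, and let $\zeta$ be so small that $\mathrm h(\zeta)<s'-s$.

For $\beta>1/\zeta$, the configurations that violate more than $\zeta N$ clauses of $\Phi_{\alpha'N}$ contribute at most $1$ to its partition function. Hence, with high probability, at least $e^{(S(\alpha')-o(1))N}$ configurations violate at most $j_*$ clauses, and $A$ contains one of them. Putting one variable from each violated clause into $U$, we get $t_{j_*}=\alpha'N$. By Lemma \ref{LemDel},
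$$
\p(t_0<\alpha N)\le\frac{C_K\zeta^{1/3}}{\alpha'-\alpha}+o(1).
$$
If $t_0\ge\alpha N$ then some solution of $\Phi_{\alpha N}$ lies within the distance $\zeta N$ of $A$. Given the formula, this has probability at most $Z_N(\infty)e^{(\mathrm h(\zeta)-s')N}$. Therefore,
$$
\limsup_{N\to\infty}\p\bigl(Z_N(\infty)\le e^{sN}\bigr)\le\frac{C_K\zeta^{1/3}}{\alpha'-\alpha}.
$$
Letting $\zeta\to0$ and then $s\to S(\alpha)$ shows that $N^{-1}\log Z_N(\infty)\to S(\alpha)$ in probability, and Lemma \ref{LemS} finishes the proof.
\qed

\begin{thebibliography}{99}

\bibitem{AM} Abbe, E., Montanari, A.: On the concentration of the number of solutions of random satisfiability formulas. Random Structures Algorithms 45 (2014).

\bibitem{AcP} Achlioptas, D., Peres, Y.: The threshold for random $k$-SAT is $2^k\log2-O(k)$. J. Amer. Math. Soc. 17 (2004).

\bibitem{AR} Achlioptas, D., Ricci-Tersenghi, F.: Random formulas have frozen variables. SIAM J. Comput. 39 (2009).

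\bibitem{ASS} Aizenman, M., Sims, R., Starr, S.: An extended variational principle for the SK spin-glass model. Phys. Rev. B 68 (2003).

\bibitem{Au} Austin, T.: Exchangeable random measures. Ann. Inst. H. Poincar\'e Probab. Statist. 51 (2015).

\bibitem{AP} Austin, T., Panchenko, D.: A hierarchical version of the de Finetti and Aldous-Hoover representations. Probab. Theory Related Fields 159 (2014).

\bibitem{vdB} van den Berg, J.: A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. Comm. Math. Phys. 152 (1993).

\bibitem{CMR} Coja-Oghlan, A., M\"uller, N., Ravelomanana, J.: Belief propagation on the random $k$-SAT model. Ann. Appl. Probab. 32 (2022).

\bibitem{DSS} Ding, J., Sly, A., Sun, N.: Proof of the satisfiability conjecture for large $k$. Ann. of Math. 196 (2022).

\bibitem{FL} Franz, S., Leone, M.: Replica bounds for optimization problems and diluted spin systems. J. Stat. Phys. 111 (2003).

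\bibitem{Fr} Friedgut, E.: Sharp thresholds of graph properties, and the $k$-sat problem. J. Amer. Math. Soc. 12 (1999).

\bibitem{KMRSZ} Krzakala, F., Montanari, A., Ricci-Tersenghi, F., Semerjian, G., Zdeborov\'a, L.: Gibbs states and the set of solutions of random constraint satisfaction problems. Proc. Natl. Acad. Sci. USA 104 (2007).

\bibitem{MMZ} M\'ezard, M., Mora, T., Zecchina, R.: Clustering of solutions in the random satisfiability problem. Phys. Rev. Lett. 94 (2005).

\bibitem{MP} M\'ezard, M., Parisi, G.: The Bethe lattice spin glass revisited. Eur. Phys. J. B 20 (2001).

\bibitem{MPZ} M\'ezard, M., Parisi, G., Zecchina, R.: Analytic and algorithmic solution of random satisfiability problems. Science 297 (2002).

\bibitem{MRS} Montanari, A., Ricci-Tersenghi, F., Semerjian, G.: Clusters of solutions and replica symmetry breaking in random $k$-satisfiability. J. Stat. Mech. (2008).

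\bibitem{NSS} Nam, D., Sly, A., Sohn, Y.: One-step replica symmetry breaking of random regular NAE-SAT II. Comm. Math. Phys. 405 (2024).

\bibitem{O1} OpenAI: The M\'ezard-Parisi formula for diluted spin glasses. Preprint (2026).

\bibitem{O2} OpenAI: Computing the random 3-SAT threshold. Preprint (2026).

\bibitem{Pbook} Panchenko, D.: The Sherrington-Kirkpatrick Model. Springer (2013).

\bibitem{Pspins} Panchenko, D.: Spin glass models from the point of view of spin distributions. Ann. Probab. 41 (2013).

\bibitem{PHE} Panchenko, D.: Hierarchical exchangeability of pure states in mean field spin glass models. Probab. Theory Related Fields 161 (2015).

\bibitem{P26} Panchenko, D.: The M\'ezard-Parisi formula. arXiv:2610.39545 (2026).

\bibitem{PT} Panchenko, D., Talagrand, M.: Bounds for diluted mean-fields spin glass models. Probab. Theory Related Fields 130 (2004).

\bibitem{SSZ} Sly, A., Sun, N., Zhang, Y.: The number of solutions for random regular NAE-SAT. Probab. Theory Related Fields 182 (2022).

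\bibitem{T} Talagrand, M.: Rigorous low-temperature results for the mean field $p$-spins interaction model. Probab. Theory Related Fields 117 (2000).

\end{thebibliography}

\end{document}
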